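# Continuity of the temperature for an arbitrary enthalpy graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that locally bounded weak solutions of $\partial_t\beta(u)-\operatorname{div}\mathbf A(x,t,u,\nabla u)\ni0$ are continuous for every coercive maximal monotone graph $\beta$. This holds in every dimension $N$, for measurable coefficients with $p$-growth, whenever $p\ge 2N/(N+1)$. For $p=2$ it settles the case $N\ge3$ left open by DiBenedetto and Vespri in 1995. The range of $p$ is sharp even for the classical Stefan graph and the $p$-Laplacian. The main tool is a De Giorgi iteration whose truncation levels are time-dependent quantiles of the solution. Its constants do not depend on $\beta$.

## 1. Introduction

Let $N\ge1$ and $p>1$. Consider
$$\partial_t\beta(u)-\operatorname{div}\mathbf A(x,t,u,\nabla u)\ni0,\tag{1.1}$$
where
$$\mathbf A\cdot\nabla u\ge\Lambda^{-1}|\nabla u|^p,\qquad |\mathbf A|\le\Lambda|\nabla u|^{p-1}.\tag{1.2}$$
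The enthalpy $\beta$ is a maximal monotone graph, and its jumps are latent heats. It is *coercive* if, for some $c>0$, we have $w_1-w_2\ge c(s_1-s_2)$ whenever $s_1>s_2$ and $w_i\in\beta(s_i)$. The question is whether the temperature $u$ is continuous with no further assumption on $\beta$.

### Previous results

* **One jump.** For $p=2$, continuity is due to Caffarelli–Evans, DiBenedetto, Sacks and Ziemer [CE, D1, S, Z]. For $p>2$ it is due to Urbano [U]. Baroni–Kuusi–Urbano [BKU] obtained a logarithmic modulus for $p\ge2$. Liao [L] treated $2N/(N+1)<p<2$. Continuity for all $1<p<2$ was claimed in [HU], but that proof has a gap; see the introduction of [L].
* **General coercive graphs.** DiBenedetto and Vespri [DV] proved continuity for $p=2$ when either $N=2$ or $\mathbf A=\nabla u$. For $N\ge3$ their proof needs a comparison function for the Laplacian. See also the survey [DUV, §5].
* **Separated transition temperatures.** Gianazza and Vespri [GV] treated finitely many jumps for $p=2$ and measurable coefficients. Gianazza and Liao [GL1] treated uniformly separated jumps for $p\ge2$. Their modulus is a power of a sixfold iterated logarithm, which improves after localization. In [GL2] they also allow infinite derivatives at the transition temperatures. In [GL1] they call continuity for a general graph "the ultimate goal". I recall a third part of this series that treats general graphs under the restriction $p\ge N$, but I have not been able to consult it.
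* **Power laws.** For $\beta(u)=|u|^{q-1}u$, Cassanello, Henriques, Kurki Schätzler and Liao [CHKL] recently completed the determination of the range of Hölder continuity. The thresholds are $p=2N/(N+1)$ and $q=N(p-1)/(N-p)$. They settle the endpoints and construct bounded discontinuous solutions beyond them.

### Results

We work with the inverse $\varphi=\beta^{-1}$. Let $\varphi:\mathbb R\to\mathbb R$ be continuous and nondecreasing. Let $B$ be a ball and $I$ a bounded open interval. A **solution** on $B\times I$ is a function $v\in L^\infty(B\times I)$ such that
$$u:=\varphi(v)\in L^p(I;W^{1,p}(B)),\qquad \partial_tv=\operatorname{div}\mathbf A\quad\text{in }\mathcal D',$$
for some measurable vector field $\mathbf A$ satisfying (1.2) almost everywhere. We do not assume that $\partial_tu$ exists, that $\mathbf A$ is monotone, or that $v$ is a limit of regularized solutions. Write $Q_r=B_r\times(-r^p,0)$.

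**Theorem 1.** Let $0<m\le1$ and $H,M\ge1$. Suppose that
$$|\varphi(s)-\varphi(s')|\le H|s-s'|^m\quad\text{for all }s,s',\qquad \gamma:=m(p-1)\ge1-\frac pN.\tag{1.3}$$
There is a function $\varpi$ with $\varpi(0+)=0$, depending only on the *data* $N,p,\Lambda,m,H,M$, such that every solution on $Q_R$ with $\operatorname{ess\,osc}v\le M$ satisfies
$$\operatorname*{ess\,osc}_{Q_r}u\le\varpi(r/R),\qquad 0<r\le R.$$
For small $s$ one can take $\varpi(s)=C(\log\frac1s)^{-\sigma}$ if $\gamma>1$, and $\varpi(s)=C(\log\log\frac1s)^{-\sigma}$ if $\gamma=1$. Here $C,\sigma>0$ depend only on the data.

A coercive maximal monotone graph has a Lipschitz inverse defined on all of $\mathbb R$. Applying Theorem 1 with $m=1$ on interior cylinders gives the following.

**Corollary 2.** Let $\beta$ be any coercive maximal monotone graph with domain $\mathbb R$, and let $p\ge2N/(N+1)$. Then every locally bounded weak solution of (1.1)–(1.2) has a continuous representative.

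The jumps of $\beta$ may be dense, and $\beta$ may have a singular continuous part. The endpoint $p=2N/(N+1)$ is new even for one jump. For one jump and $p=2$, the modulus in [BKU] is better than ours, but ours is uniform over all graphs with the given data.

**Theorem 3.** If $0<m\le1$ and $m(p-1)<1-p/N$, there are a nondecreasing $m$-Hölder function $\varphi$ and a bounded solution of $\partial_tv=\Delta_p\varphi(v)$ in $\mathbb R^N\times\mathbb R$ for which $u=\varphi(v)$ has no continuous representative.

If $1<p<2N/(N+1)$, this happens for the classical Stefan graph $\beta(u)=u+L\operatorname{sign}^+u$, for every latent heat $L>0$, and with $\partial_tu\in L^2_{\rm loc}$.

Thus (1.3) is sharp for every $N$, $p$ and $m$. The new point in Theorem 3, relative to [CHKL], is that continuity fails for the Stefan problem itself throughout the subcritical range. In particular, the gap in [HU] cannot be repaired there.

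### The method

Avelin and Lukkari [AL] faced the difficulty that constants cannot be subtracted from solutions of the porous medium equation. They ran De Giorgi's iteration directly on $(k-\varphi(v))_+$ and absorbed the time derivative into the primitive $\int_v^\infty(k-\varphi(s))_+\,ds$. We use the same truncations and the same primitive.

Their iteration compares this primitive with powers of the truncation, at the price of level-dependent constants. For a general graph that loss is too large. We avoid the comparison by choosing the level at each time so that the weighted measure of the sublevel set is prescribed. The error caused by moving the level is then an exact time derivative (Lemma 3.1). The result is a De Giorgi lemma that holds on most time slices, uniformly in $\varphi$ (Proposition 3.2). This choice of levels was suggested by parabolic rearrangement arguments such as those of [MR].

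## 2. Basic inequalities

In Sections 2 and 3 and in Lemma 4.1, $\varphi$ is only continuous and nondecreasing, and constants depend only on $N,p,\Lambda$. Suprema and infima of measurable functions are essential.

We use the following standard facts; see [D2, Chapter I].

* The Poincaré and Sobolev–Poincaré inequalities for functions vanishing on half of a ball.
* For $f\in W_0^{1,p}$,
$$\|f\|_p\le C|\{f\ne0\}|^{1/N}\|\nabla f\|_p.\tag{2.1}$$
* De Giorgi's isoperimetric inequality: for $z\in W^{1,1}(B_R)$,
$$|\{z\le\tfrac12\}|\,|\{z\ge1\}|\le CR^{N+1}\int_{\{1/2<z<1\}}|\nabla z|.\tag{2.2}$$
* Fast geometric convergence: if $Y_{n+1}\le Ab^nY_n^{1+\alpha}$ with $b>1$, $\alpha>0$ and $AY_0^\alpha\le b^{-1/\alpha}$, then $Y_n\to0$.

The class of solutions is invariant under $v\mapsto v(rx,r^pt)$, with the same $\varphi$ and $\Lambda$.

A *weight* is a nonnegative Lipschitz function of $x$ vanishing outside $B$. A time is *regular* if it is a Lebesgue point of $t\mapsto v(t)\in L^1(B)$. Almost every time is regular. For regular $t_1<t_2$ and $\psi\in W_0^{1,p}(B)$,
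$$\int\big(v(t_2)-v(t_1)\big)\psi=-\int_{t_1}^{t_2}\!\!\int\mathbf A\cdot\nabla\psi.\tag{2.3}$$
A regular time is a Lebesgue point of $\int G(v(t))w$ for every locally Lipschitz $G$ and every weight $w$. Hence the distributional relations below can be integrated between any two regular times, with no further exceptional set.

The first lemma is a form of the Alt–Luckhaus chain rule [AltL].

**Lemma 2.1.** Let $g$ be Lipschitz and nonincreasing, let $G'=-g\circ\varphi$, and let $w$ be a weight. Then
$$\frac d{dt}\int G(v)w=\int\mathbf A\cdot\nabla\big(g(u)w\big).\tag{2.4}$$

*Proof.* Put $d=v(t+h)-v(t)$ with $h>0$. Since $G$ is convex,
$$-g(u(t))\,d\le G(v(t+h))-G(v(t))\le-g(u(t+h))\,d.$$
Multiply by $w/h$, integrate in $x$, and use (2.3). The outer terms become $\int\mathbf A_h(t)\cdot\nabla(g(u(t))w)$ and $\int\mathbf A_h(t)\cdot\nabla(g(u(t+h))w)$, where $\mathbf A_h(t)=h^{-1}\int_t^{t+h}\mathbf A$. Both converge in $L^1_{\rm loc}(I)$ to the right side of (2.4). ∎

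Only the values of $g$ on the range of $u$ matter. Suppose that $g\ge0$, and that $g$ is $C^1$ with $g'<0$ on $\{g>0\}$. Taking $w=\zeta^p$ and using Young's inequality gives
$$\frac d{dt}\int G(v)\zeta^p+\frac1{2\Lambda}\int|g'(u)||\nabla u|^p\zeta^p\le C\int_{\{g(u)>0\}}\frac{g(u)^p}{|g'(u)|^{p-1}}|\nabla\zeta|^p.\tag{2.5}$$

We also need an entropy inequality of Carrillo's type [Ca], including for levels that lie inside a jump of $\beta$.

**Lemma 2.2.** For every $\lambda\in\mathbb R$ and every weight $w$,
$$\frac d{dt}\int(\lambda-v)_+w\le\int_{\{u<\varphi(\lambda)\}}\mathbf A\cdot\nabla w.$$

*Proof.* Let $k=\varphi(\lambda)$ and $L>\max\{|\lambda|,\|v\|_\infty\}$. Write $\{s\in[-L,L]:\varphi(s)=k\}=[\lambda_-,\lambda_+]$. By (2.4), the function $G(s)=\int_s^Lg\circ\varphi$ satisfies $\partial_tG(v)\le-\operatorname{div}(g(u)\mathbf A)$ in $\mathcal D'$.

Let $g$ tend boundedly and pointwise to $\mathbf 1_{(-\infty,k)}$, and then to $\mathbf 1_{(-\infty,k]}$. Since $\mathbf A=0$ almost everywhere on $\{u=k\}$, both functions $P_\pm=(\lambda_\pm-v)_+$ satisfy
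$$\partial_tP_\pm\le F:=-\operatorname{div}(\mathbf 1_{\{u<k\}}\mathbf A).$$
The maximum of two functions satisfying $\partial_tP\le F$ satisfies it too: mollify, take the maximum, and pass to the limit. It remains to note that
$$(\lambda-v)_+=\max\{P_-,\,P_+-(\lambda_+-\lambda)\}.\qquad∎$$

Call a solution **normalized** if $v\ge0$ and $\varphi(0)=0$. The time scale associated with a level $\ell>0$ is
$$\tau(\ell)=\ell\,\varphi(\ell)^{1-p}\in(0,\infty].$$

## 3. De Giorgi iteration at quantile levels

**Lemma 3.1.** Let $v$ be a normalized solution on $B\times I$. Let $\ell>0$ with $K=\varphi(\ell)>0$, let $w$ be a weight, and let $n>0$. Define
$$k(t)=\max\Big\{k\in[0,K]:\int_{\{u(t)<k\}}w\le n\Big\}.$$
Then
$$\frac1\Lambda\int_I\int_{\{u<k(t)\}}|\nabla u|^pw\le nK\ell+\Lambda K\int_I\int_{\{u<k(t)\}}|\nabla u|^{p-1}|\nabla w|.\tag{3.1}$$

No regularity of $t\mapsto k(t)$ is required.

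*Proof.* Put $a(s,t)=\int_{\{v(t)<s\}}w$ and
$$\lambda(t)=\max\{s\in[0,\ell]:a(s,t)\le n\}.$$
Both maxima exist by left continuity, and both are measurable in $t$. Moreover, $k(t)=\varphi(\lambda(t))$. Indeed, $\{u<\varphi(s)\}\subset\{v<s\}$, with equality when $s$ is the least nonnegative preimage of $\varphi(s)$.

For fixed $\lambda\in[0,\ell]$ and $k=\varphi(\lambda)$, set
$$E_\lambda(t)=\int_0^\lambda(K-\varphi(s))\,a(s,t)\,ds.$$
By Fubini's theorem,
$$E_\lambda=\int w\int_v^\infty(k-\varphi(s))_+\,ds\,dx+(K-k)\int w\,(\lambda-v)_+\,dx.$$
Apply Lemma 2.1 with $g(u)=(k-u)_+$ to the first term and Lemma 2.2 to the second. For all regular $t<t+h$ and all $\lambda\in[0,\ell]$, this gives
$$E_\lambda(t+h)-E_\lambda(t)\le\int_t^{t+h}\Theta(\varphi(\lambda),t')\,dt',\tag{3.2}$$
where
$$\Theta(k,t)=\int_{\{u(t)<k\}}\Big(\Lambda K|\nabla u|^{p-1}|\nabla w|-\Lambda^{-1}|\nabla u|^pw\Big).$$

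Now introduce the capped energy
$$\mathcal E(t)=\int_0^\ell(K-\varphi(s))\min\{a(s,t),n\}\,ds\in[0,nK\ell].$$
For every $\lambda\in[0,\ell]$,
$$\mathcal E(t)\le E_\lambda(t)+n\int_\lambda^\ell(K-\varphi(s))\,ds,$$
and equality holds for $\lambda=\lambda(t)$. Use this value of $\lambda$ at both times $t$ and $t+h$. By (3.2),
$$\mathcal E(t+h)-\mathcal E(t)\le\int_t^{t+h}\Theta(k(t),t')\,dt'.$$
Write $I=(t_-,t_+)$. Dividing by $h$ and integrating in $t$ gives, for small $h$,
$$-nK\ell\le\int_{t_-}^{t_+-h}\frac1h\int_0^h\Theta(k(t),t+s)\,ds\,dt.\tag{3.3}$$

For almost every $t$, the function $\Theta(\cdot,t)$ is continuous on $[0,K]$, because $\nabla u(t)$ vanishes almost everywhere on each level set. Also $\Theta$ is measurable in $t$, and $\max_k|\Theta(k,t)|$ is integrable. Thus $\Theta\in L^1(I;C[0,K])$. Translations are continuous in this space, so the right side of (3.3) tends to $\int_I\Theta(k(t),t)\,dt$ as $h\to0$. This proves (3.1). ∎

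**Proposition 3.2.** Let $v$ be a normalized solution on $B_R\times I$. Let $K=\varphi(\ell)>0$, and suppose that $|I|\ge\tau(\ell)R^p$. For $0<\nu\le2^{-N-1}$, put
$$I_\nu=\{t\in I:|\{u(t)<K\}\cap B_R|\le\nu|B_R|\}.$$
Then
$$\int_{I_\nu}\sup_{B_{R/2}}(K-u(t))_+\,dt\le C\nu^{1/(2N)}K|I|.\tag{3.4}$$
In particular, there is $\nu_0=\nu_0(N,p,\Lambda)>0$ such that $\inf_{B_{R/2}}u(t)>K/2$ for all $t\in I_{\nu_0}$ outside a set of measure at most $|I|/8$.

*Proof.* By scaling, assume $R=1$. For $j\ge1$ put
$$r_j=\frac12+\frac1{2j},\qquad s_j=2^{1-j}\nu|B_1|,\qquad q=2N+p.$$
Choose cutoffs $0\le\zeta_j\le1$ that equal $1$ on $B_{r_{j+1}}$, vanish outside $B_{r_j}$, and satisfy $|\nabla\zeta_j|\le4j^2$. Set
$$w_n=\sum_{j=1}^n\frac{\zeta_j^q}{s_j}.$$
Let $k_n(t)$ be the level in Lemma 3.1 for the weight $w_n$ and the threshold $n$. Write $F_n=F_n(t)=\{u(t)<k_n(t)\}$ and $B^n=B_{r_{n+1}}$. Then
$$\int_{F_n}\zeta_j^q\le ns_j\quad(j\le n),\qquad |F_n\cap B^n|\le ns_n\le\tfrac12|B^n|.\tag{3.5}$$

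*The energy below $k_n$.* Apply Young's inequality to each summand in (3.1), and use $K\ell\le K^p|I|$. This gives
$$\int_I\int_{F_n}|\nabla u|^pw_n\le CnK^p|I|+CK^p\sum_{j\le n}\frac{j^{2p}}{s_j}\int_I\int_{F_n}\zeta_j^{q-p}.$$
By Hölder's inequality and (3.5), $\int_{F_n}\zeta_j^{q-p}\le C(ns_j)^{1-p/q}$. Since $w_n\ge1/s_n$ on $B^n$, we obtain
$$\int_I\int_{F_n\cap B^n}|\nabla u|^p\le CK^p|I|\,n^{2p+2}s_n^{1-p/q}.$$
Another application of Hölder's inequality and (3.5) yields
$$\int_I\int_{F_n\cap B^n}|\nabla u|\le CK|I|\,n^4s_n^{1-1/q}.\tag{3.6}$$

*The drop between consecutive levels.* Suppose that $k_{n+1}(t)<k<k_n(t)$. Then
$$\int_{\{u<k\}}w_{n+1}>n+1,\qquad\int_{\{u<k\}}w_n\le n.$$
Subtracting gives $\int_{\{u<k\}}\zeta_{n+1}^q>s_{n+1}$, and hence $|\{u<k\}\cap B^n|>s_{n+1}$.

By (3.5), the function $(k_n(t)-u(t))_+$ vanishes on half of $B^n$. Apply the $L^1$ Sobolev–Poincaré inequality to it and let $k\downarrow k_{n+1}(t)$. For almost every $t$,
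$$(k_n-k_{n+1})_+\,s_{n+1}^{1-1/N}\le C\int_{F_n\cap B^n}|\nabla u|.$$
Together with (3.6) and $1/N-1/q\ge1/(2N)$, this gives
$$\sum_{n\ge1}\int_I(k_n-k_{n+1})_+\,dt\le CK|I|\sum_{n\ge1}n^4s_n^{1/(2N)}\le C\nu^{1/(2N)}K|I|.$$

Since $ns_n\to0$, (3.5) shows that $u(t)\ge\inf_nk_n(t)$ almost everywhere in $B_{1/2}$. For $t\in I_\nu$ we have $k_1(t)=K$, so
$$K-\inf_nk_n(t)\le\sum_n\big(k_n(t)-k_{n+1}(t)\big)_+.$$
This proves (3.4). The last assertion follows from Chebyshev's inequality. ∎

## 4. Propagation in time

The next lemma is also uniform in $\varphi$.

**Lemma 4.1.** There is $c_0=c_0(N,p,\Lambda)>0$ with the following property. Let $v$ be a normalized solution on $B_R\times I$, let $t_0$ be regular, and let $J=(t_0,t_1)\subset I$. Suppose that $v(t_0)\ge\ell>0$ on $B_R$. Put
$$\theta=\frac{|J|}{\tau(\ell)R^p},\qquad Y=\sup_{t\in J}\frac{|\{v(t)<\ell\}\cap B_R|}{|B_R|}.$$
If $\theta Y^{(p-1)/N}\le c_0$, then $v\ge\ell/2$ on $B_{R/2}\times J$.

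*Proof.* Assume $R=1$ and let $k=\varphi(\ell)$. For $n\ge0$ put
$$r_n=\tfrac12(1+2^{-n}),\qquad\ell_n=r_n\ell,\qquad Y_n=\sup_J|\{v(t)<\ell_n\}\cap B_{r_n}|.$$
The function $z=(\varphi(\ell_n)-u)_+$ satisfies $z\le k$ and $\{z>0\}\subset\{v<\ell_n\}$. Use (2.5) with $G(s)=\int_s^\infty(\varphi(\ell_n)-\varphi)_+$. Since $G\ge0$ and $G(v(t_0))=0$,
$$\int_J\int|\nabla(z\zeta)|^p\le C\int_J\int z^p|\nabla\zeta|^p.\tag{4.1}$$

Take equally spaced radii $r_n>r'>r''>r_{n+1}$. By (2.1) and (4.1),
$$\int_J\int_{B_{r'}}z^p\le C2^{np}k^p|J|\,Y_n^{1+p/N}.$$
Using (4.1) once more,
$$\int_J\int_{B_{r''}}|\nabla z|^p\le C4^{np}k^p|J|\,Y_n^{1+p/N}.$$
Now apply Lemma 2.2 with $\lambda=\ell_n$ and a cutoff between $B_{r_{n+1}}$ and $B_{r''}$. By Hölder's inequality,
$$2^{-n-2}\ell\,Y_{n+1}\le C2^n\int_J\int_{B_{r''}}|\nabla z|^{p-1}\le C2^n4^{n(p-1)}k^{p-1}|J|\,Y_n^{1+(p-1)/N}.$$
Thus $Y_{n+1}\le C4^{np}\theta\,Y_n^{1+(p-1)/N}$, and $Y_n\to0$ if $c_0$ is small. ∎

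From here through Section 5 we assume (1.3), and constants may depend on all the data.

The next lemma is the only place where $\gamma\ge1-p/N$ is used. Its first half is the usual proof of an $L^1$ Harnack inequality; compare [D2, Chapter VII] and the use of such inequalities in [L]. For power-like enthalpies, critical mass retention was proved in [CHKL, Proposition 3.1] with logarithmic cutoffs. Here we have only the upper bound $u\le Hv^m$.

**Lemma 4.2.** Suppose that $1-p/N\le\gamma<1$. Given $\mu,T>0$, there are $R\ge1$ and $\mu_1>0$, depending only on the data, $\mu$ and $T$, with the following property. If $v\le M$ is a normalized solution on $B_R\times I$, and $t_0<t_1\le t_0+T$ are regular times, then
$$\int_{B_1}v(t_0)\ge\mu\quad\Longrightarrow\quad\int_{B_R}v(t_1)\ge\mu_1.$$

*Proof.* Write $J=(t_0,t_1)$ and $\mathfrak m=\int_{B_R}v(t_1)$. For $1\le\rho\le R/4$ let $S_\rho=B_{4\rho}\setminus B_{\rho/2}$. For $e>0$ put
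$$\alpha=\frac1\gamma-1,\qquad U=u+e^m,\qquad W=e^{\alpha m}U^{-1-\alpha}.$$
Use (2.5) with $g(u)=e^{\alpha m}U^{-\alpha}\le1$ and $G(s)=-\int_0^sg\circ\varphi$, so that $-v\le G(v)\le0$. This gives
$$\int_J\int_{B_{2\rho}\setminus B_\rho}W|\nabla u|^p\le C\mathfrak m+C\rho^{-p}\int_J\int_{S_\rho}WU^p.$$
Young's inequality gives $\rho^{-1}|\nabla u|^{p-1}\le W|\nabla u|^p+\rho^{-p}W^{1-p}$. Since $WU\le1$ and $u\le Hv^m$,
$$WU^p\le W^{1-p}=e^{\gamma-1}U^{1/m}\le Ce^{\gamma-1}(v+e).$$

Take $e=b\rho^{-N}$ with $b>0$. Then
$$\rho^{-p}e^{\gamma-1}=b^{\gamma-1}\rho^{N(1-\gamma)-p}\le b^{\gamma-1}.$$
Apply (2.3) with a cutoff between $B_\rho$ and $B_{2\rho}$, and combine these bounds. For all $b>0$ and all regular $t\in[t_0,t_1]$,
$$\int_{B_\rho}v(t)\le C_*\Big(\mathfrak m+b^{\gamma-1}\int_J\int_{S_\rho}v+Tb^\gamma\Big).\tag{4.2}$$

Set $\mu_1=\mu/(4C_*)$ and $R=8^{2n}$, and suppose that $\mathfrak m<\mu_1$. Let
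$$X_j=1+\int_J\int_{B_{8^j}}v,\qquad 0\le j\le2n.$$
First take $t=t_0$ and $C_*Tb^\gamma=\mu/4$ in (4.2). This shows that $\int_J\int_{S_\rho}v\ge c'>0$, with $c'$ independent of $\rho$ and $n$. The annuli $S_{8^j}$ are disjoint, so $X_n\ge c'n$.

Next take $\rho=8^j$ and $b=X_{j+1}$ in (4.2), and integrate over $J$. This gives $X_j\le C'X_{j+1}^\gamma$, with $C'\ge1$ independent of $j$ and $n$. Consequently
$$c'n\le X_n\le (C')^{1/(1-\gamma)}\big(1+MT|B_1|8^{2nN}\big)^{\gamma^n}.$$
The right side is bounded in $n$. We reach a contradiction for an $n$ that depends only on the data, $\mu$ and $T$. ∎

## 5. Proof of Theorem 1

We show that as long as the temperature oscillates by at least $\omega$, the oscillation of the *enthalpy* drops by a fixed amount.

**Proposition 5.1.** For every $\omega\in(0,1]$ there are $\varepsilon\in(0,1)$ and $R_*>1$, depending only on $\omega$ and the data, with the following property. Let $v$ be a solution on $Q_{R_*}$ with $v_-\le v\le v_+$, where the constants $v_\pm$ satisfy
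$$v_+-v_-\le M,\qquad\varphi(v_+)-\varphi(v_-)\ge\omega.$$
Then either $v\ge v_-+\varepsilon$ on $Q_\varepsilon$, or $v\le v_+-\varepsilon$ on $Q_\varepsilon$.

### Step 1. Positivity at one time

Let $\xi\in(0,1/4)$ be a constant to be fixed in terms of the data. Put
$$k_0=\xi\omega,\qquad T=Mk_0^{1-p}\ge1,\qquad I=(-2T,-T).$$
We require $R_*\ge(2T)^{1/p}$.

At each time, one of the sets $\{u\ge\varphi(v_-)+\omega/2\}$ and $\{u\le\varphi(v_+)-\omega/2\}$ fills at least half of $B_1$. Replacing $v,\varphi,\mathbf A$ by $-v,-\varphi(-\,\cdot),-\mathbf A$ if necessary, we may assume that the first does so for $t$ in a set $S\subset I$ with $|S|\ge T/2$. After translating $v$ and $u$, we may also assume that $v_-=0=\varphi(0)$. Thus $v$ is normalized and $v\le M$.

Use (2.5) with $g(u)=(u+k_0)^{1-p}$ and $G(s)=\int_s^Mg\circ\varphi$. Since $0\le G(v)\le T$, a cutoff between $B_1$ and $B_2$ gives
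$$\int_I\int_{B_1}|\nabla\log(u+k_0)|^p\le CT,$$
where we also require $R_*\ge2$. For $t\in S$, the function $\log_+\frac{\omega}{2(u+k_0)}$ vanishes on half of $B_1$. It is at least $\log\frac1{4\xi}$ on $\{u<k_0\}$. By Poincaré's inequality,
$$\int_S|\{u(t)<k_0\}\cap B_1|\,dt\le CT\Big(\log\frac1{4\xi}\Big)^{-p}.$$
Fix $\xi$ so small that $|\{u(t)<k_0\}\cap B_1|\le\nu_0|B_1|$ on a set of times in $S$ of measure at least $T/4$.

Choose $\ell\in(0,M]$ with $\varphi(\ell)=k_0$. Then $\tau(\ell)\le T$. Proposition 3.2 therefore provides a regular time $t_0\in(-2T,-T)$ such that
$$u(t_0)>k_0/2,\quad\text{and hence}\quad v(t_0)\ge\ell_0:=\Big(\frac{k_0}{2H}\Big)^{1/m},\quad\text{on }B_{1/2}.\tag{5.1}$$
It remains to carry positivity forward to time $0$.

### Step 2. A persistence criterion, and the case $\gamma\ge1$

For $0<\lambda\le\ell_0$ let
$$\Gamma(\lambda)=\int_\lambda^{\ell_0}\varphi(s)^{1-p}\,ds\in[0,\infty].$$
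For $e>0$, use (2.5) with
$$g(u)=\big[(u+e)^{1-p}-(k_0/2+e)^{1-p}\big]_+,\qquad G(s)=\int_s^Mg\circ\varphi.$$
By (5.1), $G(v(t_0))=0$ on $B_{1/2}$. Hence $\int_{B_{1/4}}G(v(t))\le CT$ for all regular $t\in(t_0,0)$, with $C$ independent of $e$. On $\{v<\lambda\}$,
$$G(v)\ge\int_\lambda^{\ell_0}(\varphi+e)^{1-p}\,ds-2^pT.$$
Let $e\to0$. If $\Gamma(\lambda)\ge2^{p+1}T$, we obtain
$$\sup_{t_0<t<0}|\{v(t)<\lambda\}\cap B_{1/4}|\le CT/\Gamma(\lambda).$$
Now apply Lemma 4.1 on $B_{1/4}$. There is a constant $C_\sharp$, depending only on the data, such that for all $\delta\in(0,1]$ and $\lambda\in(0,\ell_0]$,
$$\tau(\lambda)\ge\delta\ \text{ and }\ \Gamma(\lambda)\ge C_\sharp T\Big(\frac T\delta\Big)^{\frac N{p-1}}\quad\Longrightarrow\quad v\ge\frac\lambda2\ \text{ on }B_{1/8}\times(t_0,0).\tag{5.2}$$

Observe that $\tau(\lambda)\ge H^{1-p}\lambda^{1-\gamma}$.

If $\gamma>1$, apply Lemma 4.1 directly on $B_{1/2}$, at the level $\min\{\ell_0,cT^{-1/(\gamma-1)}\}$ with $c$ small. This proves the proposition with
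$$\varepsilon^{-1}+R_*\le C\omega^{-C}.\tag{5.3}$$

If $\gamma=1$, then $\Gamma(\lambda)\ge H^{1-p}\log(\ell_0/\lambda)$. Apply (5.2) with $\delta=H^{1-p}$ and $\lambda=\ell_0\exp(-CT^{1+N/(p-1)})$. This proves the proposition with
$$\varepsilon^{-1}+R_*\le\exp(C\omega^{-C}).\tag{5.4}$$

For the rest of the proof of the proposition, assume $\gamma<1$.

### Step 3. Constants and a dichotomy

Apply Lemma 4.2 with $\mu=\ell_0|B_{1/2}|$ and time bound $2T$, obtaining $R$ and $\mu_1$. Put
$$R_*=\max\{2R,(2T)^{1/p}\},\qquad \ell_1=\min\Big\{\ell_0,\frac{\mu_1}{2|B_R|}\Big\},\qquad\mu_2=\frac{\mu_1}{2M}.$$
Since $t_0<-1$,
$$|\{v(t)\ge\ell_1\}\cap B_R|\ge\mu_2\quad\text{for a.e. }t\in(-1,0).\tag{5.5}$$

Choose the following in order. Each depends only on the data and $\omega$.

1. Let $D=4^{1/m}$. Choose $\nu\in(0,\nu_0]$ with $2^{p+1}D(2^N\nu)^{(p-1)/N}\le c_0$, and put $\kappa=\nu|B_R|/3$.
2. Choose a cutoff $0\le\zeta\le1$, supported in $B_{2R}$ and equal to $1$ on $B_R$, with $\int_{B_{2R}\setminus B_R}\zeta^p\le\kappa$. Put $C_1=2\Lambda(1+C\int|\nabla\zeta|^p)$, where $C$ is the constant in (2.5).
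3. By (2.2) and Hölder's inequality, choose $c_1\in(0,\kappa]$ such that $|\{\frac12<z<1\}|\ge c_1$ for every $z\in W^{1,p}(B_R)$ satisfying
$$\int_{\{z<1\}}|\nabla z|^p\le C_1,\qquad|\{z\ge1\}|\ge\mu_2,\qquad|\{z\le\tfrac12\}|\ge\kappa.$$
4. Choose an integer $n>1+2D|B_{2R}|/c_1$, and put
$$\eta=\min\Big\{\frac12,\frac{c_1}{4D^2|B_{2R}|}\Big\},\qquad\delta=\min\Big\{\frac1{2n|B_{2R}|},\frac1{4R^p}\Big\}.$$
5. Choose an integer $n'$ with $(n'-1)\delta/2\ge C_\sharp T(T/\delta)^{N/(p-1)}$.

Call a level $\lambda>0$ **slow** if $\tau(\lambda)\ge\delta$. Call it **fast** if
$$\tau(\lambda)<\delta\quad\text{and}\quad\varphi(\lambda/D)\le\varphi(\lambda)/2.$$

For every $\ell\in(0,1]$, the interval $[H^{-2/m}\ell^{1+2/\gamma},\ell]$ contains a slow or a fast level. To see this, suppose that $i\ge1$ and that none of the levels $\ell D^{-j}$, $0\le j<i$, is slow or fast. Then
$$2^{-i}\ell^{1/(p-1)}<2^{-i}\varphi(\ell)\le\varphi(\ell D^{-i})\le H4^{-i}.$$
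Hence $D^i<H^{2/m}\ell^{-2/\gamma}$, which proves the claim.

Applying the claim repeatedly, we find $n+n'$ levels in $(0,\ell_1]$. Each is slow or fast, and each is at most $\eta$ times the preceding one. All are bounded below by some $\lambda_*>0$ that depends only on the data and $\omega$.

Suppose that $n'$ of them, $\lambda_1>\dots>\lambda_{n'}$, are slow. Then
$$\Gamma(\lambda_{n'})\ge\sum_{i<n'}\int_{\lambda_i/2}^{\lambda_i}\varphi(s)^{1-p}\,ds\ge(n'-1)\frac\delta2.$$
By (5.2), $v\ge\lambda_*/2$ on $Q_{1/8}$, and we are done.

Otherwise there are $n$ fast levels $\ell_1\ge\lambda_1>\dots>\lambda_n\ge\lambda_*$ with $\lambda_{i+1}\le\eta\lambda_i$.

### Step 4. Fast levels shrink the sublevel sets at all times

This step adapts an argument of Chen and DiBenedetto [CD]. Put
$$a(s,t)=\int_{\{v(t)<s\}}\zeta^p,\qquad J_i=\Big(-1+\frac i{2n},0\Big),\qquad Y_i=\sup_{t\in J_i}a(\lambda_i,t).$$
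The sequence $Y_i$ is nonincreasing and bounded by $|B_{2R}|$. We claim that, for $i<n$,
$$Y_i\ge3\kappa\quad\Longrightarrow\quad Y_{i+1}\le Y_i-\frac{c_1}{2D}.\tag{5.6}$$

Write $\lambda=\lambda_i$ and $k=\varphi(\lambda)>0$. Let $P$ be the probability measure on $(0,\lambda)$ with density proportional to $k-\varphi(s)$. This density is nonincreasing. Since $\lambda$ is fast, $\int_0^\lambda(k-\varphi)\,ds\ge k\lambda/(2D)$. Therefore
$$P\big((0,\lambda/D)\big)\ge1/D,\qquad P\big((0,\eta\lambda)\big)\le2D\eta.\tag{5.7}$$
Let $E$ be the absolutely continuous representative of
$$E(t)=k^{-p}\int_0^\lambda(k-\varphi(s))\,a(s,t)\,ds=Z\int a(s,t)\,dP(s),$$
where $Z=k^{-p}\int_0^\lambda(k-\varphi)\,ds$. Then $0\le E\le\tau(\lambda)|B_{2R}|\le1/(2n)$.

Consider $t\in J_i$ with $E'(t)\ge-1$, ignoring a null set of times. Inequality (2.5) with $g(u)=(k-u)_+$ shows that $z=u(t)/k$ satisfies $\int_{B_R\cap\{z<1\}}|\nabla z|^p\le C_1$. By (5.5), $|\{z\ge1\}\cap B_R|\ge\mu_2$. There are two possibilities.

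* If $|\{z\le\frac12\}\cap B_R|<\kappa$, then $a(\lambda/D,t)\le2\kappa\le Y_i-c_1$, because $\{v<\lambda/D\}\subset\{z\le\frac12\}$.
* Otherwise $|\{\frac12<z<1\}\cap B_R|\ge c_1$. This set lies in $\{\lambda/D\le v<\lambda\}$, so again $a(\lambda/D,t)\le Y_i-c_1$.

In both cases (5.7) gives
$$E(t)\le E_*:=Z\Big(Y_i-\frac{c_1}D\Big).$$

Thus $E'<-1$ almost everywhere on $J_i\cap\{E>E_*\}$, and $E_*>0$. Suppose that $E(t)>E_*$ for some $t\in J_{i+1}$. Then $E>E_*$ on the whole earlier part of $J_i$, which has length greater than $1/(2n)$. Since $E'<-1$ there, this contradicts $E\le1/(2n)$.

Hence $E\le E_*$ on $J_{i+1}$. Using (5.7) again, for almost every $t\in J_{i+1}$,
$$a(\lambda_{i+1},t)-2D\eta|B_{2R}|\le\int a(s,t)\,dP(s)\le Y_i-\frac{c_1}D.$$
The choice of $\eta$ now proves (5.6).

By the choice of $n$, it follows that $Y_n<3\kappa$. Therefore
$$|\{v(t)<\lambda_n\}\cap B_R|\le\nu|B_R|\quad\text{for a.e. }t\in(-\tfrac12,0).\tag{5.8}$$

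### Step 5. Conclusion in the fast case

Put $\lambda=\lambda_n$ and $h=\tau(\lambda)R^p$. Then $H^{1-p}\lambda_*\le h\le1/4$.

By (5.8), Proposition 3.2 applies on $B_R\times(-2h,-h)$ with $K=\varphi(\lambda)$. It gives a regular time $t_1\in(-2h,-h)$ with $u(t_1)>\varphi(\lambda)/2$ on $B_{R/2}$. Since $\lambda$ is fast, $v(t_1)>\lambda/D$ there.

Apply Lemma 4.1 on $B_{R/2}\times(t_1,0)$ at the level $\lambda/D$. Since $\tau(\lambda/D)\ge\tau(\lambda)/D$, we have $\theta\le2^{p+1}D$. By (5.8), $Y\le2^N\nu$. Our choice of $\nu$ therefore gives
$$v\ge\frac{\lambda_*}{2D}\quad\text{on }B_{R/4}\times(-h,0).$$
This completes the proof of Proposition 5.1. ∎

### Iteration

Let $v$ be a solution on $Q_R$ as in Theorem 1, where $R$ is now arbitrary. Fix $\omega\in(0,1]$ and put $\rho=\varepsilon/R_*$. If $\operatorname{osc}_{Q_{\rho^jR}}u\ge\omega$, then Proposition 5.1 and scaling give
$$\operatorname*{osc}_{Q_{\rho^{j+1}R}}v\le\operatorname*{osc}_{Q_{\rho^jR}}v-\varepsilon.$$
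Since $\operatorname{osc}_{Q_R}v\le M$, it follows that
$$\operatorname*{osc}_{Q_r}u<\omega\qquad\text{whenever}\qquad\log\frac Rr\ge\Big\lceil\frac M\varepsilon\Big\rceil\log\frac{R_*}\varepsilon.$$
Together with the trivial bound $\operatorname{osc}u\le HM^m$, this proves the existence of $\varpi$. The explicit moduli follow from (5.3) and (5.4). ∎

## 6. Proof of Theorem 3

The example is obtained by truncating a singular separable solution of the type familiar from subcritical fast diffusion. The latent heat balances the flux at the truncation surface.

Assume $\gamma=m(p-1)<1-p/N$, and set
$$b=\frac p{1-\gamma}\in(p,N),\qquad\alpha=mb,\qquad L_0=p\alpha^{p-1},\qquad c=\frac{L_0(N-b)}b>0.$$
Note that $b=p+\alpha(p-1)$. For $t<0$ let $\rho=|x|(-t)^{-1/p}$, and define
$$u=f(\rho):=(1-\rho^{-\alpha})_+,\qquad v=V(\rho):=\big(L_0+c(1-\rho^{-b})\big)\mathbf 1_{\{\rho>1\}}.$$
For $t\ge0$ put $u=1$ and $v=L_0+c$. Then $u=\varphi(v)$, where
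$$\varphi(s)=\begin{cases}0,&s\le L_0,\\[2pt]1-\big(1-\frac{s-L_0}c\big)_+^m,&s>L_0.\end{cases}$$
This function is nondecreasing and $m$-Hölder.

For $t<0$, the equation $\partial_tv=\Delta_pu$ is equivalent to the distributional identity
$$\frac{\rho^N}pV'=\big(\rho^{N-1}(f')^{p-1}\big)'=\big(\alpha^{p-1}\rho^{N-b}\mathbf 1_{\{\rho>1\}}\big)'.$$
Both sides vanish for $\rho<1$. Both equal $\alpha^{p-1}(N-b)\rho^{N-b-1}$ for $\rho>1$. Both have an atom of mass $\alpha^{p-1}$ at $\rho=1$. So the equation holds for $t<0$.

We have $|\nabla u|\le\alpha/|x|$, which belongs to $L^p_{\rm loc}$ because $p<N$. Moreover, $v(t)\to L_0+c$ in $L^1_{\rm loc}$ as $t\uparrow0$. Thus the equation also holds across $t=0$.

Every cylinder $Q_r$ contains an open set on which $u=0$, while $u(x,t)\to1$ as $t\uparrow0$ for each $x\ne0$. Hence
$$\operatorname*{ess\,osc}_{Q_r}u=1\qquad\text{for all }r>0.$$

Finally let $m=1$, so that the hypothesis reads $p<2N/(N+1)$. Then
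$$u(x,t)=\Big(1-\Big(\frac{(-t)_+}{|x|^p}\Big)^{1/(2-p)}\Big)_+,\qquad v\in cu+L_0\operatorname{sign}^+u.$$
Since $\alpha=b>p$, we have $|\partial_tu|\le C\min\{|t|^{-1},|x|^{-p}\}$. This belongs to $L^2_{\rm loc}$ because $p<N$. Given $L>0$, put $\lambda=cL/L_0$. Then $\tilde u(x,t)=\lambda u(x,c\lambda^{p-2}t)$ is a bounded discontinuous solution of
$$\partial_t(\tilde u+L\operatorname{sign}^+\tilde u)-\Delta_p\tilde u\ni0.\qquad∎$$
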